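\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\mC}{\mathcal C}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
\newcommand{\mG}{\mathcal G}
\newcommand{\mS}{\mathcal S}
\newcommand{\mH}{\mathcal H}
\newcommand{\mF}{\mathcal F}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Linear stability of the Saffman--Taylor finger}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a finger of inviscid fluid that advances along a channel into a viscous fluid obeying Darcy's law. Without surface tension there are steady fingers of every width, and they are all unstable. Experiments show a stable finger that fills half of the channel. We prove that for every sufficiently small surface tension $\sigma>0$ there is a steady finger, with relative width exceeding $1/2$ by an amount of order $\sigma^{2/3}$, that is linearly stable under both symmetric and antisymmetric perturbations. In an exponentially weighted space, the spectrum consists of the simple eigenvalue due to translations and a set contained in $\real\mu\le-c\sigma^{1/3}$. The proof moves the eigenvalue problem to a complex contour, where it is dissipative outside one small region. In that region a Borel transform turns it into a transport equation with a maximum principle.
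\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A viscous incompressible fluid in a porous medium, or in a Hele-Shaw cell, moves according to Darcy's law
\[
u=\nabla\phi,\qquad \nabla\cdot u=0,
\]
where $-\phi$ is proportional to the pressure. We let the fluid occupy a part $\Omega(t)$ of the channel $|y|<\pi$. A second fluid, of negligible viscosity, displaces it from the left. With surface tension on the interface $\Gamma(t)$, the motion is given by the one-phase Muskat problem
\begin{equation}\label{HS}
\begin{gathered}
\Delta\phi=0\ \text{ in }\Omega(t),\qquad \partial_y\phi=0\ \text{ on }y=\pm\pi,\qquad \nabla\phi\to(\lambda,0)\ \text{ as }x\to+\infty,\\
\phi=\sigma\kappa\quad\text{and}\quad V_n=\partial_n\phi\quad\text{ on }\Gamma(t).
\end{gathered}
\end{equation}
Here $n$ is the unit normal pointing into $\Omega(t)$ and $V_n$ is the normal velocity. The curvature $\kappa$ is positive where the inviscid region is convex. Gravity along the channel can be removed by adding a linear function to $\phi$ and using a moving frame, so \eqref{HS} also describes the front of a very long rising bubble.

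A \emph{finger} is an interface that translates with velocity $(1,0)$ and is asymptotic to the lines $y=\pm\pi\lambda$ as $x\to-\infty$. Saffman and Taylor \cite{ST} found explicit fingers for $\sigma=0$ and each $\lambda\in(0,1)$, but at small surface tension they observed only $\lambda\approx1/2$. They also found that the explicit fingers are unstable \cite{TS58}, although the observed finger is stable. This left two questions: why the width is one half, and why the finger is stable.

On the first question, computations \cite{MS,VB} showed that only a discrete set of widths survives when $\sigma>0$. Formal asymptotics beyond all orders \cite{CDHPP,HL,Sh,T87a} explained this and predicted that $\lambda-1/2$ has order $\sigma^{2/3}$. Among rigorous results, Su \cite{Su} studied existence at fixed surface tension. Tanveer and Xie \cite{TX} excluded narrow fingers close to the explicit family. Xie and Tanveer \cite{XT} reduced existence near $\lambda=1/2$ to the vanishing of a Stokes constant, whose zeros had been located numerically and asymptotically.

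The second question is harder. The Rayleigh--Taylor condition fails at the tip, where short waves grow at rates of order $\sigma^{-1/2}$. The first calculation with surface tension suggested instability \cite{MS}. Later numerical work \cite{KL,Be} and formal analysis \cite{T87b,BPS} concluded that the narrowest finger is linearly stable. Unstable oscillatory modes have also been proposed on asymptotic grounds \cite{Xu}. To our knowledge, the linear stability of a Saffman--Taylor finger has not been proved for any $\sigma>0$.

Stability is known for bounded bubbles that are nearly round. After the results of \cite{CP,YT}, Gancedo, Garc\'ia-Ju\'arez, Patel and Strain \cite{GGPS} proved that a rising circle is stable for every ratio of gravity to surface tension. The sphere was treated recently in \cite{GGHPS}. In \cite{GGPS} the steady state is explicit and the linearized operator is essentially triangular in Fourier variables, so its spectrum can be read off. Neither fact is available for a finger.

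In this paper we prove that for all small $\sigma$ there is a linearly stable finger whose width tends to $1/2$. The precise statement is Theorem \ref{main}.

The proof has two main ideas. First, eigenfunctions continue analytically into the fluid. We make an energy estimate on a contour that runs along the walls and crosses the channel far ahead of the tip. On this contour the instability of the tip is absent. Every unstable eigenfunction is forced to concentrate at the crossing, on the scale $\sigma^{1/3}$ in the conformal variable. Its limit solves a third order ordinary differential equation, whose coefficient is a nonexplicit solution of the inner equation of selection theory.

Second, we apply a Borel transform to this limit problem. It becomes a transport equation on $[0,1]$, with a damping term and a nonlocal term. We show that the damping is the larger of the two. This excludes the whole closed right half-plane at once. One antisymmetric mode, which moves the finger off the axis, is neutral at leading order. The positivity of a Volterra kernel shows that it cannot cause instability.

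Several tools come from earlier work. The inner equation goes back to \cite{CDHPP,T87a}, following the method of \cite{KS}. Relaxing a condition at the tip to construct fingers is the idea of \cite{VB}, used rigorously in \cite{XT}. Borel transforms of nonlinear differential equations are studied systematically in \cite{Co}, and exponential weights for travelling waves are due to \cite{Sa}. We include a construction of the finger because the stability proof needs precise information on its analytic continuation.

\subsection{Outline}
Section \ref{sec:form} derives the steady and linearized equations. Section \ref{sec:main} fixes notation and states the main theorem. Section \ref{sec:inner} solves the inner equation and proves its linear rigidity. The finger is constructed in Section \ref{sec:exist}. Section \ref{sec:apriori} contains the estimates on the complex contour, and Section \ref{sec:stab} completes the proof.

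\section{Contour dynamics formulation}\label{sec:form}

In this section we write the problem in a conformal variable $\alpha$. We identify $(x,y)$ with $z=x+iy$. Unless stated otherwise, a prime is a derivative in $\alpha$.

\subsection{Parametrization}
We parametrize the fluid by the strip $\Sigma=\{0<\imag\alpha<\pi/2\}$. The real line corresponds to the interface, with the tip at $\alpha=0$. The upper edge corresponds to the walls, and the point $i\pi/2$ to $x=+\infty$. Set
\[
\tau=\alpha-i\pi/2,\qquad m=i\tanh(\tau/2).
\]
Then $m$ maps $\Sigma$ onto the right half of the unit disc, and $m=\sech\alpha+i\tanh\alpha$ on $\R$. For a curve $z(\alpha)$ that runs from the upper tail to the lower one,
\[
n=n_1+in_2=\frac{iz'}{|z'|},\qquad \kappa=\frac{dn}{dz}=-\frac{\imag(z''/z')}{|z'|}.
\]

Let $T$ be the Fourier multiplier $-i\tanh(\pi k/2)$, and define
\begin{equation}\label{Cdef}
\mC g(\alpha)=\frac1\pi\int_\R\sech(\tau-\beta)\,g(\beta)\,d\beta,\qquad |\imag\tau|<\pi/2 .
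\end{equation}
This function is holomorphic and has boundary value $g+iTg$ on $\R$. For real $g$ it is real on the walls. Its parity in $\tau$ is the parity of $g$. The Dirichlet-to-Neumann operator of $\Sigma$, with a Neumann condition on the walls, is $\Lambda=T\partial_\alpha$.

\subsection{The steady equation}
Let $a=2\lambda-1$ and $W=-(1-a)\log\cosh\alpha$. The explicit fingers are given by
\[
z_a'=-\frac im(1+am^2).
\]
On $\R$ this equals $W'-i(1+a)\sech\alpha$. We look for a real odd function $v\in H^2(\R)$ such that
\begin{equation}\label{steady}
z'=z_a'+\mC v,\qquad z(0)=0,\qquad v=\sigma\kappa' .
\end{equation}

Suppose that $a$, $\sup|\mC v|$ and $\sup|\imag(z-z_a)|$ are small. Then $z(\R)$ is a symmetric embedded curve in the channel, asymptotic to $y=\pm\pi\lambda$. The function $z'$ is real on the walls and has residue $-2$ at $\tau=0$. By the argument principle, $z$ maps $\Sigma$ conformally onto the region ahead of the curve. Up to a constant, $\phi=\real(z-W)$ solves \eqref{HS} with $V_n=n_1$. Hence \eqref{steady} gives a finger.

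Let $s$ be arclength. The tangential velocity of the fluid relative to the finger is $q=-W'/|z'|$, and \eqref{steady} gives
\begin{equation}\label{steady2}
\sigma\kappa_s=n_2+q .
\end{equation}

\subsection{Linearization}
Displace a finger by $\eta n$ in its own frame, keeping the flux at infinity fixed. The curvature changes by $-\eta_{ss}-\kappa^2\eta$. The perturbation of the potential therefore has boundary value $-P$, where
\[
P=n_1\eta+\sigma(\eta_{ss}+\kappa^2\eta).
\]
The kinematic condition becomes $\eta_t+(q\eta)_s=\Lambda P/|z'|$. In terms of $Y=|z'|\eta$, the linearization of \eqref{HS} is
\begin{equation}\label{Ldef}
Y_t=\mL Y,\qquad \mL Y=-(q\eta)'+\Lambda P .
\end{equation}
The operator $\mL$ preserves parity. By translation invariance it annihilates
\[
Y^e=2|z'|n_1=iz'(1+n^{-2}).
\]
The next identity has a meaning off the real line.

\begin{lemma}\label{lem:identity}
Let $u=\eta/n=Y/(iz')$, $b=-1/z'$ and $\mM Y=i\sigma z'(n^3u_z)_{zz}$. Then
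\begin{equation}\label{identity}
\begin{aligned}
(\mu-\mL)Y&=iz'\big[\sigma(n^3u_z)_{zz}-u_z+\mu u\big]+i\mC P'\\
&=\mu Y+(bY)'+\mM Y+i\mC P' .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
On the interface $\partial_z=(i/n)\partial_s$ and $n_s=-i\kappa n$. Hence $n^3u_z=n(i\eta_s-\kappa\eta)$ and
\[
(n^3u_z)_z=-(\eta_{ss}+\kappa^2\eta)-i\kappa_s\eta .
\]
By \eqref{steady2}, $\sigma(n^3u_z)_z-u=-P-iq\eta$. Thus $iz'$ times the bracket in \eqref{identity} equals $\mu Y+(q\eta)'-iP'$. It remains to add $i\mC P'=iP'-\Lambda P$.
\end{proof}

\section{Notation and main results}\label{sec:main}

\subsection{Notation}
We use the two scales
\[
\eps=\sigma^{1/2},\qquad h=\sigma^{1/3}.
\]
Constants $c,C>0$ do not depend on $\sigma$ unless this is indicated. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $\sigma\to0$. A norm without a subscript is an $L^2$ norm. We set
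\[
\varpi(\alpha)=\sech(\alpha/4),\qquad H^k_\varpi=\{Y:\ \varpi Y\in H^k(\R)\},\qquad L^2_\varpi=H^0_\varpi .
\]
For functions on a half-line, $f*g(p)=\int_0^pf(p-s)g(s)\,ds$, and $f^{*j}$ is the convolution of $j$ copies of $f$.

\subsection{Main results}

\begin{thm}\label{main}
There are constants $A_*\in(0.42,0.60)$ and $c,\sigma_0>0$ such that for every $\sigma\in(0,\sigma_0)$ problem \eqref{HS} has a smooth symmetric finger with the following properties.
\begin{enumerate}
\item Its width and shape satisfy
\[
\lambda=\tfrac12+\big(\tfrac12A_*+o(1)\big)\sigma^{2/3},\qquad \sup_\Sigma|z'/z_0'-1|=o(1).
\]
\item The operator $\mL$, with domain $H^3_\varpi$, generates an analytic semigroup on $L^2_\varpi$. Zero is an algebraically simple eigenvalue, with eigenfunction $Y^e$. The rest of the spectrum lies in
\[
\{\real\mu<-c\,\sigma^{1/3}\}.
\]
\item If $\Pi$ is the spectral projection onto $Y^e$, then
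\[
\|e^{t\mL}Y-\Pi Y\|_{L^2_\varpi}\le C_\sigma\, e^{-c\sigma^{1/3}t}\,\|Y\|_{L^2_\varpi},\qquad t\ge0 .
\]
\end{enumerate}
\end{thm}

\begin{remark}
No symmetry is assumed of the perturbation. The space $L^2_\varpi$ contains $L^2$ and $L^\infty$. In particular, translations give the only bounded eigenfunctions with $\real\mu\ge0$. The weight discounts disturbances that have travelled far down the sides of the finger. Without it the essential spectrum would reach $\mu=0$.
\end{remark}

\begin{remark}
The theorem concerns the linearized flow. We do not treat nonlinear stability or a finger of positive viscosity. We also make no claim on the size of $C_\sigma$, which is expected to be very large because of transient growth \cite{Be}.
\end{remark}

\begin{remark}
The only numerical input is in Section \ref{sec:inner}. It consists of values of the Gamma function and elementary facts about polynomials built from one explicit polynomial of degree five.
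\end{remark}

\section{The inner problem}\label{sec:inner}

In this section we study the equation
\begin{equation}\label{inner}
2N_{ZZ}=A+e^{-Z}-N^{-2},
\end{equation}
which will describe the continuation of $hn$ near $\tau=0$. The main results are Propositions \ref{prop:rigid} and \ref{prop:sign}. Put
\[
X=\tfrac43e^{-3Z/4},\qquad N=e^{Z/2}(1-\Xi(X)),\qquad A=2\,\Gamma(\tfrac13)(\tfrac34)^{4/3}\beta=(3.6509\ldots)\beta .
\]
Then \eqref{inner} becomes
\begin{equation}\label{innerX}
\Xi_{XX}-\Xi=\frac{\Xi_X}{3X}+\frac{4(1-\Xi)}{9X^2}+Q(\Xi)-\Gamma(\tfrac13)\beta X^{-4/3},\qquad Q(\Xi)=\sum_{j\ge2}\frac{j+1}2\,\Xi^j .
\end{equation}

\begin{lemma}\label{lem:plus}
For $R$ large and $|A|\le2$, equation \eqref{innerX} has a holomorphic solution $\Xi_+$ in the sector $S_R=\{0\le\arg(X-R)\le3\pi/4\}$, with $|\Xi_+|+|\partial_X\Xi_+|\le C|X|^{-4/3}$. It is holomorphic in $A$. There is $\delta_0>0$, independent of $R$, such that it is the only solution in $S_R$ with $|\Xi|+|\Xi_X|\le\delta_0$.
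\end{lemma}

\begin{proof}
Let $E$ be the right side of \eqref{innerX}. For bounded solutions the equation is equivalent to
\[
(\Xi+\Xi_X)(X)=-\int_0^\infty e^{-s}E(X+s)\,ds,\qquad (\Xi-\Xi_X)(X)=\int_0^{\infty e^{3\pi i/4}}e^{s}E(X+s)\,ds .
\]
Both rays stay in $S_R$, and $|X+s|\ge c|X|$ on them. The Lipschitz constant of $E$ with respect to $(\Xi,\Xi_X)$ is $O(\delta_0+1/R)$. We apply the contraction principle in the supremum norm, with and without the weight $|X|^{4/3}$.
\end{proof}

We write $N_+$ for the corresponding solution of \eqref{inner}. We seek a value of $A$ for which it is real on the real axis.

\subsection{The equation in the Borel plane}
In this subsection and the next two, a prime is a derivative in the Borel variable $p$. For $\Xi(X)=\int_0^\infty e^{-pX}\xi(p)\,dp$ with $\xi(0)=0$, equation \eqref{innerX} multiplied by $X$ is the Laplace transform of
\begin{equation}\label{borel}
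\tfrac73p\,\xi-(1-p^2)\xi'=\mG(\xi)-\beta p^{-2/3},\qquad
\mG(\xi)=\tfrac49(1-1*\xi)+\sum_{j\ge2}\frac{j+1}2(\xi^{*j})' .
\end{equation}
We will determine $\beta$ by requiring that $\xi$ be bounded at $p=1$. On $W^{1,1}(0,1)$ we use the norm
\[
\|g\|_*=|g(0)|+\int_0^1|g'|\,dp .
\]

\begin{lemma}\label{lem:S}
For $g\in W^{1,1}(0,1)$ there are a unique number $\beta$ and a unique bounded function $\xi=\mS g$ such that $\xi(0)=0$ and $\frac73p\xi-(1-p^2)\xi'=g-\beta p^{-2/3}$. Moreover,
\[
|\beta|\le0.315\|g\|_*,\qquad \sup|\mS g|\le\tfrac12\|g\|_*,\qquad \|\mS g\|_*\le0.71\|g\|_* .
\]
\end{lemma}

\begin{proof}
Let $\omega=(1-p^2)^{1/6}$. The solution is
\begin{equation}\label{Sformula}
(1-p^2)^{7/6}\xi=\int_0^p\omega\,(\beta s^{-2/3}-g)\,ds,\qquad \beta=\frac1I\int_0^1\omega g\,ds,
\end{equation}
where $I=\int_0^1\omega s^{-2/3}ds=\frac12B(\frac16,\frac76)=2.8914\ldots$. Also $\int_0^1\omega\,ds=\frac12B(\frac12,\frac76)=0.9107\ldots$.

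By superposition it suffices to prove the bounds when $g$ is the indicator function of $[p_0,1]$. Then $0<\beta\le0.315$, and $\xi(1)=\frac37(1-\beta)>0.29$.

We have
\[
-\frac{d}{ds}\frac{(1-s^2)^{7/6}}{1+s}=\omega\,\frac{1+4s/3}{1+s},
\]
and the last fraction increases. So $\int_p^1\omega\le(1-p^2)^{7/6}/(1+4p/3)$. In \eqref{Sformula} the values of $g$ on $[0,p]$ contribute negatively, and $\int_0^p\omega s^{-2/3}\le3p^{1/3}$. Therefore
\[
\xi(p)\le\frac{3p^{1/3}}{I\,(1+4p/3)}<\frac12 ,
\]
the middle expression being largest at $p=3/8$.

Next we show that $\xi$ first increases and then decreases. It increases on $[0,p_0]$. For $p\ge p_0$, the value $\xi(p)$ is a weighted average over $[p,1]$ of $G(s)=\frac37(s^{-1}-\beta s^{-5/3})$, and $\xi'$ has the sign of $\xi-G$. The function $G$ increases up to some $p_1<1$ and then decreases. Thus $\xi'<0$ beyond $\max(p_0,p_1)$, and any critical point in $(p_0,p_1)$ is a strict maximum. It follows that $\xi\ge0$ and $\|\xi\|_*=2\max\xi-\xi(1)<0.71$.
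\end{proof}

\begin{prop}\label{prop:borel}
Equation \eqref{borel} has a solution $\xi\in W^{1,1}(0,1)$ with $\xi(0)=0$, $0.116\le\beta\le0.164$ and
\begin{equation}\label{xibounds}
0\le\xi\le0.2,\qquad \int_0^1\xi\le0.176,\qquad \xi+1*\xi\le0.325,\qquad \|\xi\|_*\le0.262 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: an approximate solution.} Let $r=p^{2/3}$, $\beta_0=0.1398$ and
\[
\xi_0=p^{1/3}\big(0.4194-0.4446\,r-0.1356\,r^2+0.7048\,r^3-0.632\,r^4+0.2\,r^5\big).
\]
Then $r\xi_0'$ is a polynomial of degree five in $r$. Its Bernstein coefficients on $[0,1]$ are, to three places,
\[
0.140,\quad 0.051,\quad -0.061,\quad -0.030,\quad -0.073,\quad -0.049 .
\]
Hence $\xi_0'$ changes sign exactly once, and the same test applies to $3\xi_0'-0.29$. The sign changes occur near $r=0.36$ and $r=0.27$. Direct evaluation gives
\[
\max\xi_0<0.16,\qquad \xi_0(1)=0.112,\qquad \int_0^1\xi_0<0.138,\qquad \max(3\xi_0-0.29p)<0.428 .
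\]
We also have $\xi_0'\ge-0.1$ and $\xi_0+2p\xi_0'\ge0$. Each of these is an inequality for a quintic in $r$ with one negative Bernstein coefficient, whose term is dominated by its two neighbours. Consequently
\[
\xi_0\ge0,\qquad \|\xi_0\|_*\le0.208,\qquad \xi_0+1*\xi_0\le0.25,
\]
where the last bound holds because $\xi_0+1*\xi_0$ is increasing.

Let $\varphi=(\xi_0*\xi_0)'=\xi_0'*\xi_0$. Then $\varphi\le0.16^2$. Also $\varphi\ge0$, since $p\varphi=(\xi_0+2p\xi_0')*\xi_0$. The formula
\[
(p^\nu*p^{\tilde\nu})'=\frac{\Gamma(\nu+1)\Gamma(\tilde\nu+1)}{\Gamma(\nu+\tilde\nu+1)}\,p^{\nu+\tilde\nu}
\]
shows that $\varphi$ is a polynomial in $r$ without constant term. The coefficients of $r,\dots,r^{11}$ are, to six places,
\begin{gather*}
0.155373,\ -0.279698,\ 0.022426,\ 0.410760,\ -0.490231,\ 0.199031,\\
0.040274,\ -0.074994,\ 0.035974,\ -0.008604,\ 0.000871 .
\end{gather*}
In particular $0.01891<\int_0^1\varphi\,dp<0.019$.

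\emph{Step 2: the residual.} Let $g_0=\frac73p\xi_0-(1-p^2)\xi_0'+\beta_0p^{-2/3}$. This is a polynomial in $r$, and $\xi_0=\mS g_0$. The part of $\mG(\xi_0)-g_0$ without the terms $j\ge3$ is
\begin{multline*}
e=\tfrac32\varphi-0.000156-0.226\,r+0.386333\,r^2-0.3152\,r^3+1.298333\,r^4\\
-3.38304\,r^5+3.440889\,r^6-1.219048\,r^7,
\end{multline*}
again to six places. Expand $10^5e$ in the Chebyshev polynomials $T_j(2r-1)$, $0\le j\le11$. With errors below $0.1$, the coefficients are
\[
-36.5,\ -26.8,\ 8.5,\ -5.3,\ -2.2,\ -0.1,\ -33.3,\ -15.7,\ 0,\ 0,\ 0,\ 0 .
\]
Since $T_j$ has total variation $2j$ and $|e(0)|<0.00016$, we obtain $\|e\|_*\le0.008$. For $j\ge3$ we have $(\xi_0^{*j})''=\varphi*\xi_0'*\xi_0^{*(j-3)}$. Hence
\[
\|\mG(\xi_0)-g_0\|_*\le0.008+0.019\cdot0.208\sum_{j\ge3}\frac{j+1}2\,0.138^{j-3}\le0.018 .
\]

\emph{Step 3: derivatives of $\mG$.} If $f(0)=0$, then $D\mG(\xi_0)f=k*f'$, where
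\[
k=k_0+\sum_{j\ge3}\binom{j+2}2\xi_0^{*j},\qquad k_0=3\xi_0-\tfrac49p+6\,\xi_0*\xi_0 .
\]
By Step 1, $k_0'\le3\xi_0'-0.29$ and $k_0(1)>0.005$. So $\|k_0\|_*\le2\cdot0.428-0.005=0.851$, and
\[
\|D\mG(\xi_0)\|\le\|k\|_*\le0.851+0.019\sum_{j\ge3}\binom{j+2}2\,0.138^{j-2}\le0.885 .
\]
If $\|\xi\|_{L^1}\le0.176$, Young's inequality gives $\|D^2\mG(\xi)\|\le3(1-0.176)^{-4}\le6.6$.

\emph{Step 4: the fixed point.} Let $\|g-g_0\|_*\le0.075$. By Lemma \ref{lem:S},
\[
\|\mS g-\xi_0\|_*\le0.0533,\qquad \sup|\mS g-\xi_0|\le0.0375 .
\]
The map $g\mapsto\mG(\mS g)$ sends this ball into itself and is a contraction, because
\[
0.018+0.885\cdot0.0533+3.3\cdot0.0533^2<0.075,\qquad 0.71\,(0.885+6.6\cdot0.0533)<0.9 .
\]
The fixed point gives a solution $\xi=\mS g$ with $|\beta-\beta_0|\le0.315\cdot0.075$ and with the upper bounds in \eqref{xibounds}.

For $p\ge10^{-3}$ we have $\xi_0>0.04$, so $\xi>0$. For $p\le10^{-3}$ positivity follows from \eqref{Sformula}, since $g\le1<\beta p^{-2/3}$ there.
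\end{proof}

We let $A_*\in(0.42,0.60)$ be the value of $A$ that corresponds to this $\beta$.

\subsection{The real inner solution}

\begin{lemma}\label{lem:real}
The function $\xi$ extends to $(0,\infty)$ with $e^{-Lp}\xi\in L^1$ for some $L$. For $A=A_*$, its Laplace transform coincides with $\Xi_+$ where both are defined.
\end{lemma}

\begin{proof}
We integrate \eqref{borel} once:
\[
(1-p^2)\xi=K[\xi]:=\int_0^p\Big(\frac{s\xi}3-\frac49(1-1*\xi)+\beta s^{-2/3}\Big)ds-\sum_{j\ge2}\frac{j+1}2\,\xi^{*j}.
\]
Note that $K[\xi](1)=0$. On $[1,1+\delta]$, the derivative $K[\xi]'$ is the sum of a known bounded function, the term $p\xi/3$, and the convolution of $\xi|_{[1,1+\delta]}$ with a known $L^1$ function. Thus $\xi\mapsto K[\xi]/(1-p^2)$ is a contraction of $L^\infty(1,1+\delta)$, with constant close to $1/6$ when $\delta$ is small.

On $(1+\delta,\infty)$ the same map is a contraction of a small ball of $L^1(e^{-Lp}dp)$ when $L$ is large. Indeed, the linear terms have norm $O(1/L)$, and the norms of the known terms tend to zero as $L\to\infty$.

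The Laplace transform $\Xi_*$ is bounded and solves \eqref{innerX} for $\real X>L$. It is $O(X^{-4/3})$ on the real axis, because $\xi=O(p^{1/3})$. On that axis $f=\Xi_*-\Xi_+$ is therefore a bounded solution of
\[
f_{XX}-\frac{f_X}{3X}=\big(1+O(X^{-4/3})\big)f .
\]
By the Liouville--Green theorem \cite[Ch.~6]{Ol}, this equation has a basis of solutions asymptotic to $X^{1/6}e^{\pm X}$. So $E=X^{-1/6}e^Xf$ has a limit along the real axis, which is nonzero unless $f=0$.

In a quadrant $\{\real X\ge L_1,\ \imag X\ge0\}$ we have $|E|\le Ce^{|X|}$, and $E\to0$ along the vertical side. By the Phragm\'en--Lindel\"of theorems \cite[\S5.6]{Ti}, $E$ is bounded and its limits along the two sides agree. Hence $f=0$.
\end{proof}

Thus $N_+$ is real on the real axis when $A=A_*$. By reflection it extends to a solution $N_*$ in $|\arg(X-R)|\le3\pi/4$.

\subsection{Linear rigidity}
We call a function \emph{tame} if it is holomorphic and polynomially bounded in $\{|X|>R_1,\ |\arg X|<\theta_1\}$ for some $R_1$ and some $\theta_1>\pi/2$. By Cauchy's estimates, $\partial_Z=-\frac34X\partial_X$ preserves polynomial bounds in smaller sectors.

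\begin{prop}\label{prop:rigid}
Let $w$ be tame, and write $\mathcal Jw=w-(N_*^3w)_{ZZ}$.
\begin{enumerate}
\item[(a)] If $\mu w=(\mathcal Jw)_Z$ and $\real\mu\ge0$, then $w=0$.
\item[(b)] If $\mathcal Jw=m_1+m_2e^{-Z/2}$ with constants $(m_1,m_2)\ne(0,0)$, then $m_2\ne0$ and $m_1/m_2$ is real and negative.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho=3\xi-3\xi^{*2}+\xi^{*3}$ and $\rho_1=1-1*\rho$. Then
\[
N_*^3=\frac{16}{9X^2}\Big(1-\int_0^\infty e^{-pX}\rho\,dp\Big).
\]
On $[0,1]$, the bounds \eqref{xibounds} give $\xi^{*2}\le0.0352$, $\xi^{*3}\le0.0062$ and $1*\xi^{*3}\le0.0055$. It follows that
\begin{gather*}
-0.106\le\rho\le0.607,\qquad 0.466\le\rho_1\le1,\qquad \|\rho\|_*\le0.262\,(3+3\cdot0.176+0.176^2)\le0.94,\\
\rho_1-\rho\ge1-3\cdot0.325-0.0062-0.0055>0 .
\end{gather*}
For $0\le s\le p\le1$ we deduce that $|\rho_1(s)-3p\rho(s)|\le1.36$, and that
\begin{equation}\label{kernels}
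\rho_1(s)-p\rho(s)>0,\qquad \int_0^p|\rho_1(s)-3p\rho(s)-p^2\rho'(s)|\,ds\le2.3\,p .
\end{equation}

For a tame function $w=O(|X|^{\nu})$ with $0\le\nu<1$, define
\[
\check w(p)=\frac1{2\pi i}\int e^{pX}w(X)\frac{dX}X ,
\]
integrating over the boundary of a sector of opening larger than $\pi$. This function is real analytic on $(0,\infty)$, and in particular at $p=1$. It is $O(p^{-\nu})$ near zero, and its Laplace transform is $w/X$. The derivative $\partial_Z$ corresponds to $\frac34p\partial_p$. Hence $\mathcal Jw$ corresponds to $\check w-(p\partial_p)^2(1*\rho_1*\check w)$, which equals
\begin{equation}\label{Jborel}
(1-p^2)\check w-p\int_0^p\big(\rho_1(s)-p\rho(s)\big)\check w(p-s)\,ds .
\end{equation}

(a) If $w=O(|X|^\nu)$, the equation gives $(\partial_Z-\mu)w=O(|X|^{\nu-2})$. Integrating along rays and using $\real\mu\ge0$, we get $w=O(1+|X|^{\nu-1})$. After finitely many steps, $w$ is bounded. We apply $p\partial_p$ to \eqref{Jborel} and find
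\[
\tfrac43\mu\check w=p(1-p^2)\check w'-3p^2\check w-p\int_0^p\big(\rho_1(s)-3p\rho(s)-p^2\rho'(s)\big)\check w(p-s)\,ds .
\]
Let $M_0=\sup_{(0,1]}|\check w|$. By \eqref{kernels}, wherever $\check w\ne0$ we have
\[
(1-p^2)|\check w|'\ge p\,\big(3|\check w|-2.3M_0\big).
\]
Suppose that $|\check w(p_0)|>0.8M_0$ for some $p_0<1$. Then $|\check w|'\ge0.1M_0\,p/(1-p^2)$ on $(p_0,1)$, so $\check w$ is unbounded at $p=1$. This is impossible, and thus $M_0=0$. By analyticity $w=0$.

(b) If $m_2=0$, part (a) with $\mu=0$ gives $w=0$, and then $m_1=0$. So we may take $m_2=1$. Applying (a) to $w(X)-\overline{w(\bar X)}$ shows that $m_1$ and $\check w$ are real. Iterating the equation shows that $w-e^{-Z/2}$ is bounded.

Since $e^{-Z/2}=(3X/4)^{2/3}$, the expression \eqref{Jborel} equals $m_1+c_1p^{-2/3}$ with $c_1>0$, and $\check w>0$ near zero. Let $p_0$ be the first zero of $(1-p^2)\check w$ in $(0,1]$. By \eqref{kernels}, the expression \eqref{Jborel} is negative at $p_0$. Hence $m_1<0$.
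\end{proof}

\begin{prop}\label{prop:sign}
The value of $\imag N_+$ at $X=2R$ changes sign as $A$ crosses $A_*$.
\end{prop}

\begin{proof}
It vanishes at $A_*$. Let $f=\partial_AN_+|_{A=A_*}$, so that $f_{ZZ}-N_*^{-3}f=\frac12$. Suppose that $\imag f=0$ at $X=2R$. On the real axis, $\imag f$ solves the homogeneous equation and tends to zero as $Z\to-\infty$. It vanishes by the maximum principle. By reflection, $w=N_*^{-3}f$ is then tame, and $\mathcal Jw=-\frac12$. This contradicts Proposition \ref{prop:rigid}(b). So the zero is simple.
\end{proof}

\section{Existence of the finger}\label{sec:exist}

In this section we take $a=Ah^2$ with $0\le A\le1$. We first solve \eqref{steady} up to a scalar defect $d$. We then continue the solution to the inner region, which determines the sign of $d$. We use the norm
\[
\|w\|_\eps=\|w\|+\eps\|w'\|+\eps^2\|w''\|,
\]
for which $\sup|w|+\eps\sup|w'|\le C\eps^{-1/2}\|w\|_\eps$.

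\subsection{A relaxed problem}

\begin{lemma}\label{lem:half}
For $g\in L^2(0,\infty)$, the problem $\eps^2w''+w/m=g$, $w(0)=0$, has a unique solution in $H^2(0,\infty)$, and
\[
\|w\|_\eps\le C\eps^{-1/2}\|g\|,\qquad \eps|w'(0)|\le C\eps^{-3/4}\|g\| .
\]
If $g\in H^2$, then $\|w\|_\eps\le C\|g\|_{H^2}$ and $|\eps w'(0)-ig(0)|\le C\eps\|g\|_{H^2}$.
\end{lemma}

\begin{proof}
Recall that $1/m=\sech\alpha-i\tanh\alpha$. Testing the equation with $\bar w$ and $\bar w\tanh\alpha$ gives
\[
\int_0^\infty\big(|w|^2+\eps^2|w'|^2\big)\tanh\alpha\,d\alpha\le3\|g\|\|w\|,\qquad \eps\|w'\|\le\|w\|+\|g\| .
\]
The function $E=|w|^2+\eps^2|w'|^2$ satisfies $|E'|\le2|g||w'|+4|w||w'|\tanh\alpha$. Therefore
\[
\sup E\le C\eps^{-1}\|g\|(\|w\|+\|g\|).
\]
Splitting the half-line at $\alpha=\eps^{1/2}$, we find $\|w\|^2\le\eps^{1/2}\sup E+C\eps^{-1/2}\|g\|\|w\|$. The first two bounds follow. The adjoint problem is the complex conjugate one, so the same bounds give existence.

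For $g\in H^2$, the function
\[
mg-g(0)\,m^{1/4}\exp\Big(-\frac i\eps\int_0^\alpha m^{-1/2}\Big)
\]
vanishes at zero and solves the equation up to $O(\eps^2\|g\|_{H^2})$ in $L^2$. We apply the first two bounds to its difference from $w$.
\end{proof}

\begin{prop}\label{prop:relaxed}
Let $\psi=e^{-\alpha^2}$. For small $\sigma$ there are a real odd function $v\in H^2(\R)$ and a number $d\in\R$, continuous in $A$, such that $z'=z_a'+\mC v$ satisfies
\begin{equation}\label{relaxed}
v-\sigma\kappa'=d\,\psi\sgn\alpha,\qquad \|v\|_\eps+|d|\le C\eps^{7/4}.
\end{equation}
\end{prop}

\begin{proof}
Let $\mF(v)=v-\sigma\kappa'$, so that $\|\mF(0)\|_{H^2}\le C\eps^2$. Let $\mH$ be the Hilbert transform, and set
\[
\mathcal Av=v+\eps^2\real\big(m(1+i\mH)v''\big).
\]
The expression $\kappa'$ is the sum of a term linear in $z'''$ and a term quadratic in $z''$, with coefficients smooth in $z'$. The symbol of $T-\mH$ decays exponentially. Hence, for $\|v\|_\eps\le\eps^{3/2}$,
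\[
\|(D\mF(v)-\mathcal A)f\|\le C\eps\|f\|_\eps .
\]

Given a real odd $F\in L^2$, we apply Lemma \ref{lem:half} with $g=(F+d\psi)/m$. By the last assertion of that lemma, there is exactly one real $d$ for which $\imag w'(0)=0$. The pair $(w,d)$ is linear in $F$, and
\[
\|w\|_\eps+|d|\le C\min\big(\eps^{-3/4}\|F\|,\ \|F\|_{H^2}\big).
\]
The extension $w(-\alpha)=-\overline{w(\alpha)}$ lies in $H^2(\R)$ and solves $w+\eps^2mw''=F+d\psi\sgn\alpha$.

Put $v=\real[(1+i\mH)w]$. This function is odd, and $(1+i\mH)v=(1+i\mH)w$. Thus
\[
\mathcal Av=F+d\psi\sgn\alpha+\eps^2\real\big(i[m,\mH]w''\big).
\]
By Calder\'on's estimate $\|[m,\mH]f'\|\le C\sup|m'|\,\|f\|$ \cite{Ca}, the last term is $O(\eps\|w\|_\eps)$ in $L^2$.

We can therefore write $\mF(v)-d\psi\sgn\alpha=\mF(0)+F+\mathcal E(F)$. On the ball $\|F+\mF(0)\|\le\eps^{5/2}$ we have $\|w\|_\eps+|d|\le C\eps^{7/4}$. On this ball $\|\mathcal E(F)\|\le C\eps^{11/4}$, and $\mathcal E$ has Lipschitz constant at most $C\eps^{1/4}$. We conclude by the contraction principle.
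\end{proof}

The function $\mC v$ is $O(\eps^{5/4})$ in $|\imag\tau|\le\pi/2$ and vanishes at $\tau=0$. Hence
\begin{equation}\label{J}
J:=z'/z_0'=1+O(\eps^{5/4}|m|^2)\qquad\text{for }|\imag\tau|\le\pi/2 .
\end{equation}
On $\R$, the functions $z''$ and $\kappa$ are uniformly bounded, and $|\imag(z-z_a)|\le C\|v\|$.

\subsection{Continuation of the normal}
On $\R$ we have $2\real z'=z'(1-n^{-2})$. For $\alpha>0$, equation \eqref{relaxed} is thus the ordinary differential equation
\begin{equation}\label{nODE}
2\sigma n_{zz}=f-n^{-2},\qquad f=1-\frac{2(W'+d\psi)}{z'}=1-\frac{(1-a)(1-m^2)+2id\psi m}J .
\end{equation}
The coefficient $f$ is holomorphic in $\Sigma$. By \eqref{J} and \eqref{relaxed},
\begin{equation}\label{fasym}
f=(A+o(1))h^2+(1+o(1))m^2 .
\end{equation}

In $\Sigma_+=\Sigma\cap\{\real\alpha>0\}$ we use the variables
\[
\chi=\frac i\eps\int_{i\pi/2}^\alpha m^{1/2}\,d\alpha,\qquad e^{-Z/2}=\frac mh,\qquad X=\tfrac43e^{-3Z/4}.
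\]
For bounded $X$ we have $\chi=X+o(1)$ and $dZ/dz=1+o(1)$. In general $|\chi|\ge c\,(\min(|\tau|,1)/h)^{3/2}$.

\begin{prop}\label{prop:cont}
For $R$ large and $\sigma$ small, $n$ extends as a holomorphic solution of \eqref{nODE} to $\Sigma_+\cap\{|\chi|\ge R/2\}$, and
\begin{equation}\label{nbound}
|mn-1|\le C|\chi|^{-1}+o(1).
\end{equation}
If $\sigma\to0$ and $A$ converges, then $hn\to N_+$ uniformly on bounded subsets of $S_R$. At $X=2R$, the sign of $\imag n$ is the sign of $-d$.
\end{prop}

\begin{proof}
Define $U=(U_1,U_2)$ by $mn=1+U_1$ and $\eps n_z=-m^{1/2}U_2$. Let
\[
\nu=\frac{d\log m}{d\chi}=\frac{\eps(1+m^2)}{2m^{3/2}}=O(|\chi|^{-1}).
\]
Then \eqref{nODE} is the system
\[
\partial_\chi U_1=JU_2+\nu(1+U_1),\qquad \partial_\chi U_2=\frac J2\Big(\frac f{m^2}-\frac1{(1+U_1)^2}\Big)-\frac\nu2U_2 .
\]
For $U_\pm=U_1\pm U_2$ and small $|U|$, this gives
\[
\partial_\chi U_\pm=\pm U_\pm+O(|U|^2+|\chi|^{-1})+o(1).
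\]
Consider a path along which $\real\chi$ decreases and $|d\chi|\le3|d\real\chi|$. We integrate $U_+$ from its first point and $U_-$ from its last point. If $|U|\le\delta_1$ on the path, with $\delta_1$ a small absolute constant, we obtain
\begin{equation}\label{pathbound}
\sup_{\rm path}|U|\le C\max_{\rm ends}|U|+C\sup_{\rm path}|\chi|^{-1}+o(1).
\end{equation}

The map $\chi$ is one-to-one on $\Sigma_+$, because $\arg\chi'\in[\pi/2,3\pi/4]$. Its image $\mathcal D$ is convex. It is bounded by a real segment, the ray $\arg\chi=3\pi/4$, and an arc which is the image of $\{\alpha\ge0\}$. The direction of this arc increases strictly from $\pi/2$ to $3\pi/4$. On the arc, $U=o(1)$.

To each $\chi_1\in\overline{\mathcal D}$ with $|\chi_1|\ge R/2$ we attach a path. It starts on the arc and runs horizontally to the left until $\chi_1$. It then continues in the direction $e^{5\pi i/8}$ up to its last point in $\overline{\mathcal D}$, which lies on the arc. The path depends continuously on $\chi_1$, and $|\chi|\ge c|\chi_1|$ on it.

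Call $\chi_1$ good if the solution with the known values at the first point exists on the whole path, satisfies $|U|\le\delta_1$, and takes the known values at the last point. Points far out on the arc are good, since their paths reduce to a point. The set of good points is closed by continuous dependence. It is also open: \eqref{pathbound} improves the bound to $\delta_1/2$, and the continuation of a solution is unchanged by small deformations of the path. By connectedness every point is good. This proves \eqref{nbound}.

By \eqref{fasym} and the Arzel\`a--Ascoli theorem, subsequences of $hn$ converge to solutions of \eqref{inner} with $|\Xi|+|\Xi_X|\le C/|X|$. Lemma \ref{lem:plus} identifies the limit as $N_+$.

Finally, on the imaginary $\alpha$ axis $z$ is real, $m$, $J$ and $\psi$ are positive, and
\[
\sigma(\imag n)_{zz}=\frac{\real n}{|n|^4}\,\imag n-d\,\frac{\psi m}J .
\]
Here $\real n>0$ by \eqref{nbound}. At the tip $n=1$ and $n_z=\kappa$ are real. So $\imag n$ has the sign of $-d$ at all later points.
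\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Fix a small $\delta>0$. By Propositions \ref{prop:sign} and \ref{prop:cont}, the defect $d$ has opposite signs at $A=A_*\pm\delta$ when $\sigma$ is small. Hence $d$ vanishes at values $A_\sigma\to A_*$. For these values \eqref{steady} holds, and the estimate of the shape is \eqref{J}.

The finger is smooth. Indeed, if $v\in H^k$ with $k\ge2$, then $\kappa\in H^{k+1}$ by \eqref{steady}. The imaginary part of $(\log(z'/z_a'))'$ is then in $H^k(\R)$. Its real part is in $H^k(\R)$ as well, because the function belongs to the Hardy space of a strip above $\R$. Thus $v\in H^{k+1}$.
\end{proof}

From now on we work with these fingers. Since $d=0$, the function $n$ extends across the imaginary axis by reflection, and \eqref{nbound} holds on both sides. Moreover, $hn\to N_*$ locally uniformly in $|\arg(X-R)|\le3\pi/4$.

\section{\textit{A priori} estimates on a complex contour}\label{sec:apriori}

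The main result of this section is Proposition \ref{prop:compact}. It says that an approximate eigenfunction must concentrate near $\tau=0$, with a specific profile.

\subsection{The contour}
For a small constant $\vartheta$ and a large constant $M$, chosen below in this order, set
\[
\Theta(\zeta)=\zeta-i\vartheta-\frac{i\vartheta M}{1+i\zeta/M},\qquad \alpha(\zeta)=\frac{i\pi}2+h\Theta(\zeta),\qquad \imag\zeta\le0 .
\]
Then
\[
|\Theta_\zeta-1|\le\vartheta,\qquad \imag\Theta\le\imag\zeta-\vartheta,\qquad |\Theta|\ge\vartheta M/4 .
\]
Let $\gamma=\alpha(\R)$. The discs of radius $\vartheta h/2$ centred on $\gamma$ lie in the region where \eqref{nbound} holds.

We call $Y$ \emph{admissible} if it is even or odd on $\R$, extends holomorphically up to $\gamma$, and $\varpi Y$ and its derivatives are bounded in $L^2$ on the curves that interpolate vertically between $\R$ and $\gamma$. These bounds may depend on $\sigma$. If $Y$ is admissible, then so is $\mL Y$, and \eqref{identity} holds up to $\gamma$. We write
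\[
V=\varpi Y,\qquad \tilde V(\zeta)=h^{1/2}V(\alpha(\zeta)),\qquad \|Y\|_\gamma=\|\tilde V\|_{L^2(\R)} .
\]

\begin{lemma}\label{lem:hardy}
Let $Y$ be admissible, with $\|Y\|_\gamma\le1$. Then $\|V\|_{H^k(\R)}\le C_k$ for every $k$. We can write $\tilde V=\tilde V_-+\tilde V_+$, where $\tilde V_-$ is bounded in the Hardy space of the lower half-plane and
\[
\sup_\R|\tilde V_+|\le Ch^{1/2},\qquad \|\partial_\zeta^k\tilde V_+\|\le C_kh^k .
\]
In $\Sigma\cap\{\imag\tau\le-Ch\}$ we have
\begin{equation}\label{pointwise}
|V|\le C|\imag\tau|^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $V_\pm$ be the parts of $V|_\R$ with positive and negative frequencies. Then $V_-$ is a Cauchy integral over $\R$, which we deform to $\gamma$. The resulting kernel differs from the kernel for the line $\imag\alpha=\pi/2$ by a term with quadratic decay. Hence $\|V_-\|_{H^k(\R)}\le C_k$.

By parity $V_+(\alpha)=\pm V_-(-\alpha)$, so $V_+$ obeys the same bound. It is holomorphic in the upper half-plane, which gives the bounds for $\tilde V_+$. The function $V_-=V-V_+$ is holomorphic everywhere below $\gamma$, so $\tilde V_-$ is in the Hardy space. Estimate \eqref{pointwise} is the usual pointwise bound in that space.
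\end{proof}

We also need two bounds for the nonlocal term. By \eqref{Cdef}, \eqref{relaxed} and \eqref{J},
\begin{equation}\label{nonlocal}
\|\mC P'\|_\gamma+\sup_{|\tau|\le1}|\mC P'|\le C\|\varpi P\|,\qquad \|\varpi(P-Y\sech\alpha)\|\le C\eps^{5/4}\|V\|_{H^3(\R)} .
\end{equation}

\subsection{The energy estimate}

\begin{prop}\label{prop:energy}
There are $\vartheta,M,c_0,L>0$ such that, for small $\sigma$, for $\real\mu\ge-c_0$ and for admissible $Y$,
\[
\|\tilde V\|_{H^{3/2}}\le C\Big(\|(\mu-\mL)Y\|_\gamma+\|\tilde V\|_{L^2(-L,L)}+\|V\sech\alpha\|_{L^2(\R)}\Big).
\]
\end{prop}

\begin{proof}
We multiply \eqref{identity} by $h^{1/2}\varpi$, restrict it to $\gamma$, and take the real part of its $L^2(d\zeta)$ product with $\tilde V$. Until $M$ is fixed, constants without a subscript do not depend on $\vartheta$ or $M$.

\emph{The capillary term.} We have
\[
\mM Y=h^3\partial_\alpha\Big(\frac1{z'}\partial_\alpha\Big(\frac{n^3}{z'}\partial_\alpha\frac Y{z'}\Big)\Big),\qquad h\partial_\alpha=\Theta_\zeta^{-1}\partial_\zeta,\qquad \frac n{z'}=\frac{i\,mn}J .
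\]
We use \eqref{J}, \eqref{nbound} and Cauchy's estimates on discs of radius $\vartheta h/2$. They show that $\varpi\mM\varpi^{-1}$ acts on $\tilde V$ as
\[
-i\partial_\zeta^3+\sum_{j=0}^3e_j\partial_\zeta^j,\qquad \|e_j\|_{C^2}\le C\vartheta+C_\vartheta M^{-1}+o(1).
\]
The symbol of $-i\partial_\zeta^3$ is $|k|^3$ on negative frequencies. The positive frequencies of $\tilde V$ come only from $\tilde V_+$, and by Lemma \ref{lem:hardy} they contribute $o(1)\|\tilde V\|^2$. So the capillary term is at least
\[
\big\||\partial_\zeta|^{3/2}\tilde V\big\|^2-\big(C\vartheta+C_\vartheta M^{-1}+o(1)\big)\|\tilde V\|_{H^{3/2}}^2 .
\]

\emph{The transport term.} Regard $b=J^{-1}\tanh(\tau/2)$ as a function of $\tau$. It is real for real $\tau$ and vanishes at zero. Near the real $\tau$ axis it converges to $\tanh(\tau/2)$, together with its derivatives. We have
\[
\varpi(bY)'=bV'+\big(b'+\tfrac14b\tanh(\alpha/4)\big)V .
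\]
The coefficient of $\partial_\zeta\tilde V$ is $b(h\Theta)/(h\Theta_\zeta)$. It differs from the real function $b(h\zeta)/h$ by at most $C\vartheta+C_M/(1+|\zeta|)$. This difference contributes at most
\[
(C\vartheta+C_M/L)\|\tilde V\|_{H^1}^2+C_M\|\tilde V\|_{H^1}\|\tilde V\|_{L^2(-L,L)} .
\]
After an integration by parts, the remaining terms give $\int(D(h\zeta)+o(1))|\tilde V|^2d\zeta$, where
\[
D(x)=\frac14\sech^2\frac x2+\frac14\tanh\frac x2\cdot\frac{\sinh(x/2)}{\cosh(x/2)+\cos(\pi/4)} .
\]
The function $D$ has a positive lower bound, which we call $2c_0$.

\emph{Conclusion.} The term $\mu Y$ contributes at least $-c_0\|\tilde V\|^2$. By \eqref{nonlocal} and Lemma \ref{lem:hardy},
\[
\|\mC P'\|_\gamma\le C\|V\sech\alpha\|+o(1)\|\tilde V\| .
\]
We choose $\vartheta$ small, then $M$ large, then $L$ large, and finally $\sigma$ small. The errors are absorbed and the estimate follows.
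\end{proof}

\subsection{Concentration}
If $\|Y\|_\gamma\le1$, then \eqref{pointwise} shows that $u=Y/(iz')$ satisfies
\begin{equation}\label{ubound}
h^{-1/2}|u|\le C\,|\tau/h|\,|\imag\tau/h|^{-1/2}\qquad\text{for }\imag\tau\le-Ch .
\end{equation}
For bounded $X$ we have $X=\frac43(i\tau/2h)^{3/2}+o(1)$. So the half-plane $\imag\tau<0$ corresponds in the limit to $|\arg X|<3\pi/4$. It follows that $h^{-1/2}u$, as a function of $X$, has subsequential limits as $\sigma\to0$, and that these limits are tame.

\begin{prop}\label{prop:compact}
Consider a sequence $\sigma\to0$, numbers $\mu$ with $\liminf\real\mu\ge0$, and admissible functions $Y$ with $\|Y\|_\gamma=1$ and $\|(\mu-\mL)Y\|_\gamma\to0$. Then $\mu\to0$. Along a subsequence, $h^{-1/2}u(\alpha(\zeta))$ converges to a nonzero constant, locally uniformly in $\imag\zeta<0$.
\end{prop}

\begin{proof}
Pass to a subsequence along which $\mu\to\mu_0\in\mathbb C\cup\{\infty\}$. We apply Lemma \ref{lem:hardy} both to $Y$ and to $(\mu-\mL)Y$.

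\emph{The outer limit.} We may assume that $Y\to Y_0$ locally uniformly in $0\le\imag\alpha<\pi/2$. We may also assume that $Y_0(-\alpha)=\iota Y_0(\alpha)$ with a fixed sign $\iota$. We claim that $Y_0=0$. If $\mu_0=\infty$, this follows on dividing \eqref{identity} by $\mu$. Otherwise \eqref{nonlocal} gives
\begin{equation}\label{outer}
\mu_0Y_0+\big(Y_0\tanh(\tau/2)\big)'=-i\mC\big[(Y_0\sech\alpha)'\big].
\end{equation}
The right side is holomorphic in $|\imag\tau|<\pi/2$ and has parity $-\iota$ in $\tau$.

In that strip the only singular point of \eqref{outer} is $\tau=0$. Since $\real\mu_0\ge0$, exactly one solution is holomorphic there. All the others behave like $\tau^{-1-2\mu_0}$, which \eqref{pointwise} forbids. So $Y_0$ is the holomorphic solution, and by uniqueness $Y_0(i\pi-\alpha)=-\iota Y_0(\alpha)$.

The two symmetries make $Y_0$ an entire function with $Y_0(\alpha+i\pi)=-Y_0(\alpha)$. Thus $Y_0=\sum_{j\in\mathbb Z}y_je^{(2j+1)\alpha}$. Integrating over a vertical period and using \eqref{pointwise}, we get
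\[
|y_j|\,e^{(2j+1)x}\le Ce^{|x|/4}\qquad\text{for all }x\in\R .
\]
Hence $Y_0=0$, and so $\|V\sech\alpha\|\to0$.

\emph{The inner limit.} By Proposition \ref{prop:energy}, $\tilde V$ is bounded in $H^{3/2}$ and $\|\tilde V\|_{L^2(-L,L)}$ is bounded below. By Rellich's theorem and Lemma \ref{lem:hardy}, a subsequence of $\tilde V_-$ has a nonzero weak limit in the Hardy space. Therefore $h^{-1/2}u(\alpha(\zeta))$ converges locally uniformly in $\imag\zeta<0$ to a nonzero holomorphic function $u_0$. As a function of $X$, it is tame.

Divide \eqref{identity} by $ih^{1/2}z'$. For bounded $X$ we have $1/z'=O(h)$. The nonlocal term tends to zero by \eqref{nonlocal}, and the left side tends to zero by \eqref{pointwise}. Since $\sigma n^3\to N_*^3$ and $u_0\ne0$, the number $\mu_0$ is finite and
\[
\mu_0u_0=\mathcal J(\partial_Zu_0).
\]
We differentiate this and apply Proposition \ref{prop:rigid}(a) to $w=\partial_Zu_0$. It follows that $u_0$ is constant, and then that $\mu_0=0$.
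\end{proof}

Let $\alpha_*=\alpha(-i)$. Proposition \ref{prop:compact} has the following consequence. Along any sequence with $\sigma\to0$ and $\liminf\real\mu\ge0$, we eventually have
\begin{equation}\label{coercive}
\|Y\|_\gamma\le C\|(\mu-\mL)Y\|_\gamma\qquad\text{for all admissible $Y$ with }Y(\alpha_*)=0 .
\end{equation}
Otherwise we would obtain a limit that is a nonzero constant and vanishes at $\zeta=-i$.

\section{Spectral stability}\label{sec:stab}

In this section we prove parts (2) and (3) of Theorem \ref{main}. We first reduce the problem to eigenvalues, and then examine those close to zero.

\subsection{Reduction to eigenvalues}

\begin{lemma}\label{lem:ess}
For each small $\sigma$, the operator $\mL$ with domain $H^3_\varpi$ generates an analytic semigroup on $L^2_\varpi$. Its spectrum in $\real\mu>-1/8$ consists of isolated eigenvalues of finite multiplicity. Its even and odd generalized eigenfunctions are admissible.
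\end{lemma}

\begin{proof}
As $\alpha\to\pm\infty$ we have $|z'|\to1-a$, $q\to\pm1$ and $n_1,\kappa\to0$. All derivatives of these functions tend to zero. The principal part of $\mL$ is $\sigma\Lambda|z'|^{-3}\partial_\alpha^2$. The symbol of $\Lambda$ is holomorphic in $|\imag k|<1$, so $\varpi\Lambda\varpi^{-1}-\Lambda$ has order zero. At infinity the transport term contributes $-\frac1{4(1-a)}|V|^2$ to the quadratic form.

G\aa rding's inequality therefore gives
\[
\real\langle\varpi\mL Y,V\rangle\le-\tfrac18\|V\|^2-\tfrac\sigma4\|V\|_{H^{3/2}}^2+C_\sigma\|V\|_{L^2(-L_\sigma,L_\sigma)}^2 .
\]
The form is bounded on $H^{3/2}$, so $\mL$ is sectorial. Its domain is $H^3_\varpi$ by elliptic regularity. The operator $\mL-C_\sigma1_{(-L_\sigma,L_\sigma)}$ has no spectrum in $\real\mu>-1/8$, and $\mL$ is a relatively compact perturbation of it. The second assertion follows from the analytic Fredholm theorem.

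An eigenfunction belongs to every $H^k_\varpi$. Regard \eqref{identity} as a linear ordinary differential equation for it, with the given forcing $\mC P'$. The coefficients and the forcing are holomorphic between $\R$ and $\gamma$. For fixed $\sigma$ the coefficients are bounded there, and the leading one is bounded away from zero. So the eigenfunction extends, and Gronwall's inequality on vertical segments gives the weighted $L^2$ bounds. Generalized eigenfunctions are treated by induction.
\end{proof}

\subsection{The two neutral modes}
The even mode $Y^e$ satisfies $\mL Y^e=0$ and has $u^e=1+n^{-2}$. For odd perturbations we use
\[
Y^o=-i\Big(\tanh\alpha+\frac2\pi\,\alpha\sech\alpha\Big)=\frac{u^o_0}m,\qquad u^o_0=1-\frac{i\tau}\pi\sech^2\frac\tau2 .
\]
At $\sigma=0$ this mode moves the finger sideways; compare the asymmetric fingers of \cite{TS59}. Its function $u$ is $u^o=u^o_0/J$. Both modes are admissible, and both have $\|Y\|_\gamma\le Ch^{-1/2}$. Locally uniformly in $\zeta$,
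\begin{equation}\label{modes}
u^e\to1,\qquad u^o\to1,\qquad h^{-1}u^o_z\to\frac1\pi e^{-Z/2}.
\end{equation}

The function $i(u^o_0-1)$ is holomorphic in $\Sigma$, real on the walls, and decays at infinity. Its real part on $\R$ is $iY^o\sech\alpha$. Hence $u^o_0-1=\mC[Y^o\sech\alpha]$. By \eqref{identity}, \eqref{J} and \eqref{nonlocal}, the transport and nonlocal terms cancel up to a small error:
\begin{equation}\label{residual}
\mL Y^o=-\mM Y^o+O(\eps^{5/4}).
\end{equation}
The error bound holds in $\|\cdot\|_\gamma$, and pointwise for $|\tau|\le1$. Cauchy's estimates on discs of radius $\vartheta h/2$ give $|\mM Y^o|\le Ch/|m|$ on $\gamma$. Therefore
\[
\|\mL Y^o\|_\gamma\le Ch^{1/2}.
\]

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
Suppose that along a sequence $\sigma\to0$ there are eigenvalues $\mu$ with
\begin{equation}\label{contra}
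\liminf\,\real\mu/h\ge0,
\end{equation}
whose eigenfunctions $Y$ are not multiples of $Y^e$. We may assume that they are all even or all odd. By Proposition \ref{prop:compact}, $\mu\to0$.

In the even case let $Y^*=Y^e$ and $\ell=|\mu|$. In the odd case let $Y^*=Y^o$ and $\ell=|\mu|+h$. Write $Y=c_*Y^*+Y_1$ with $Y_1(\alpha_*)=0$. Then $(\mu-\mL)Y_1=-c_*(\mu-\mL)Y^*$, and \eqref{coercive} gives
\[
\|Y_1\|_\gamma\le C|c_*|\,h^{-1/2}\ell .
\]
Since $Y$ is not a multiple of $Y^e$, we have $c_*\ne0$ and $\ell\ne0$. We normalize $c_*=1$.

Let $u_1=Y_1/(iz')$. By \eqref{ubound}, a subsequence of $u_1/\ell$ converges to a tame function $u_\infty$. We may assume that $\mu/\ell\to m_1$. In the odd case let $m_2=\lim h/(\pi\ell)$, and in the even case let $m_2=0$. Then $(m_1,m_2)\ne(0,0)$.

Divide the equation for $Y_1$ by $iz'\ell$ and use \eqref{identity}. For bounded $X$, the nonlocal term is $O(h^{1/2})$ by \eqref{nonlocal}. The error in \eqref{residual} contributes $O(\eps^{5/4})$. With \eqref{modes}, the limit is
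\[
(N_*^3\partial_Zu_\infty)_{ZZ}-\partial_Zu_\infty=-m_1-m_2\big(N_*^3e^{-Z/2}\big)_{ZZ}.
\]
So the tame function $w=\partial_Zu_\infty+m_2e^{-Z/2}$ satisfies
\[
\mathcal Jw=m_1+m_2e^{-Z/2}.
\]
Proposition \ref{prop:rigid}(b) gives $m_2\ne0$, which excludes the even case. In the odd case it gives $\mu/h\to m_1/(\pi m_2)<0$, contrary to \eqref{contra}.

Hence there is $c>0$ such that, for small $\sigma$, the only eigenfunctions with $\real\mu\ge-ch$ are the multiples of $Y^e$.

Suppose next that $\mL Y=Y^e$ has a solution along a sequence $\sigma\to0$. We may take it even, with $Y(\alpha_*)=0$. By \eqref{coercive}, $\|Y\|_\gamma\le Ch^{-1/2}$. The same limit, now with $\ell=1$, gives a tame solution of $\mathcal Jw=1$. This contradicts Proposition \ref{prop:rigid}(b). So zero is algebraically simple, and Lemma \ref{lem:ess} completes the proof of (2).

For an analytic semigroup the growth bound equals the spectral bound. Applying this on the kernel of $\Pi$ gives (3).
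\end{proof}

\end{document}
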